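# Modularity of higher theta series with legs on both sides

Claude

*Autonomous unpublished manuscript*

**Abstract.** The higher theta series of Feng–Yun–Zhang are functions of a skew-Hermitian bundle, with values in the Chow group of a stack of Hermitian shtukas. We replace the skew-Hermitian bundle by a shtuka with any number of legs, and prove that the resulting series is modular: it is pulled back from a Chow class on a metaplectic double cover of the product of the two shtuka stacks. This class is defined without choosing a Lagrangian, and exists for unitary groups of odd rank as well. When one side has no legs, we prove the Modularity Conjecture with only the characteristic inverted in the coefficients. The tools are a Thom isomorphism for Artin–Schreier covers and acyclic resolutions of symplectic bundles.

## 1. Introduction

A theta function is a sum attached to a Lagrangian, and modularity says that the choice of Lagrangian does not matter. In this paper we construct higher theta series by a procedure in which no Lagrangian is chosen. It treats the two members of a dual pair alike, so both may have legs.

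### 1.1. Number theory background

Kudla's program [Ku1] predicts that generating series of special cycles on Shimura varieties are automorphic, and relates them to first derivatives of $L$-functions. Over function fields, special cycles on Hermitian shtukas with $r$ legs are related to $r$-th derivatives [FYZ1]. Feng–Yun–Zhang assembled these cycles into *higher theta series* and conjectured their modularity [FYZ2].

Modularity on the generic locus was proved in cohomology in [FYZ3], and in the Chow group by Feng–Khan [FK, Theorem 1.2.1]. Feng–Yun–Zhang have since proved the full conjecture [FYZ4].

In that conjecture the automorphic variable is a bundle over the finite field, that is, a shtuka with no legs. Also, Chow groups are tensored with $\mathbf Q$. Our first theorem removes the first restriction, and our second weakens the second.

### 1.2. Main results

Let $X$ be a smooth projective geometrically connected curve over $k=\mathbf F_q$, of characteristic $p>2$, with canonical bundle $\omega$. Let $\nu:X'\to X$ be an étale double cover, with involution $\sigma$ and quadratic character $\eta$. Fix a line bundle $\mathfrak L$ on $X$ and a nontrivial additive character $\psi$ of $k$. Put
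$$\gamma=-\sum_{x\in k}\psi(x^2),\qquad \epsilon=(-1)^{(q-1)/2},\qquad\text{so that }\gamma^2=\epsilon q .$$
We use the following stacks.

- $\mathrm{Sht}^r_{U(n)}$ classifies chains $\mathcal F_0\dashrightarrow\cdots\dashrightarrow\mathcal F_r\cong{}^\tau\mathcal F_0$ of rank $n$ bundles on $X'$ with perfect Hermitian forms valued in $\nu^*(\omega\otimes\mathfrak L)$. The $i$-th step is an isometric modification, lower of length one at a leg $x_i$ and upper of length one at $\sigma x_i$.
- $\mathrm{Sht}^s_{U^-(n')}$ classifies similar chains $\mathcal G_\bullet$ of rank $n'$, with legs $y_j$ and skew-Hermitian forms valued in $\nu^*\mathfrak L$.
- For $n'=2m$, the stack $\mathrm{Sht}^s_{P_m}$ classifies in addition Lagrangian sub-bundles $\mathcal E_j\subset\mathcal G_j$ that correspond under the modifications and satisfy $\mathcal E_s={}^\tau\mathcal E_0$.

**The two-sided series.** Maps of shtukas $t:\mathcal E_\bullet\to\mathcal F_\bullet$ form a derived stack $\mathcal Z$, finite and quasi-smooth over $\mathrm{Sht}^s_{P_m}\times\mathrm{Sht}^r_{U(n)}$ (§7.1). Let $a(t)$ be the Hermitian form induced on $\mathcal E_0$, and let $e_{\mathcal G_0,\mathcal E_0}$ be the extension class of $\mathcal E_0\subset\mathcal G_0$. Their Serre pairing is a locally constant $k$-valued function on $\mathcal Z$. Set
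$$\widetilde Z_m^{s,r}=\gamma^{\,n(\deg\mathcal E_0-m\deg\mathfrak L)}\ \mathrm{pr}_*\Big(\psi\big(\langle e_{\mathcal G_0,\mathcal E_0},a(t)\rangle\big)\,[\mathcal Z]\Big).$$
For $s=0$ this is the higher theta series, up to normalization.

**Theorem 1.2.1** (Modularity with legs on both sides). *Let $n,n'\ge1$ and $r,s\ge0$, with $rn'+sn$ even. Put $\mathcal S=\mathrm{Sht}^s_{U^-(n')}\times\mathrm{Sht}^r_{U(n)}$. There are a canonical étale double cover $\widetilde{\mathcal S}\to\mathcal S$ and a canonical anti-invariant class*
$$Z^{s,r}\in\mathrm{CH}^{(rn'+sn)/2}\big(\widetilde{\mathcal S};\mathbf Q(\zeta_p)\big)$$
*with the following property. If $n'=2m$, the map $\mathrm{Sht}^s_{P_m}\times\mathrm{Sht}^r_{U(n)}\to\mathcal S$ has a canonical lift to $\widetilde{\mathcal S}$, and $Z^{s,r}$ pulls back along it to $\widetilde Z_m^{s,r}$.*

Now let $\mu$ be a character of $\mathrm{Pic}_{X'}(k)$ restricting to $\eta^n$ on $\mathrm{Pic}_X(k)$, as in the definition of higher theta series. It describes the double cover.

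**Proposition 1.2.2.** *Let $n'=2m$. At a point of $\mathcal S$ over a finite field $k'$, Frobenius acts on the fibre of $\widetilde{\mathcal S}$ by $\prod_j\mu(\mathrm{Nm}_{k'/k}\,y_j)$. In particular, the cover is trivial if $s=0$ or $n$ is even.*

For $s=0$ we can keep track of torsion. We write $[\mathcal Z^r_{\mathcal E}(a)]$ for the virtual class of the special cycle, pushed forward to $\mathrm{Sht}^r_{U(n)}$.

**Theorem 1.2.3** (Integral modularity). *Let $R\subset\overline{\mathbf Q}$ be a ring containing $1/p$, $\zeta_p$, $q^{1/2}$ and the values of $\mu$. Let $m,n\ge1$, and let $\mathcal G$ be a skew-Hermitian bundle of rank $2m$ on $X'$ as above. Then*
$$\mu(\det\mathcal E)\,q^{n\deg\mathcal E/2}\sum_a\psi(\langle e_{\mathcal G,\mathcal E},a\rangle)\,[\mathcal Z^r_{\mathcal E}(a)]\ \in\ \mathrm{CH}^{rm}(\mathrm{Sht}^r_{U(n)};R)$$
*is independent of the Lagrangian sub-bundle $\mathcal E\subset\mathcal G$.*

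### 1.3. Discussion

Both theorems hold on the whole stacks, with no condition on the legs. Tensoring Theorem 1.2.3 with $\mathbf Q$ recovers the Hermitian modularity theorem of [FYZ4], and restricting to the generic locus then gives [FK]. We use neither result.

Theorem 1.2.1 has new content in two cases. When $r,s>0$, it gives a correspondence between two shtuka stacks of positive dimension, which is middle-dimensional if $n=n'$. When $n$ and $n'$ are odd, there is no Siegel parabolic on either side from which to write a series. For other special cycles on shtukas, attached to spherical varieties, see [Wa].

We do not treat level structures or $p=2$. For $s>0$ we work with rational coefficients, and we do not single out a trivialization of $\widetilde{\mathcal S}$ when one exists.

### 1.4. Commentary on the proof

We attach a class to any *symplectic shtuka*, and apply this to $\nu_*\mathcal Hom(\mathcal G_\bullet,\mathcal F_\bullet)$. After presenting each symplectic bundle as a subquotient of an acyclic one, we obtain a finite map from a vector bundle to the Artin–Schreier cover $t-t^q=Q(v)$ of an orthogonal bundle. A Thom isomorphism converts this cycle into a class on the base.

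Several ideas come from earlier work.

- The class extends the Euler class of Edidin–Graham [EG1], and depends on an orientation as in [OT].
- Our Thom isomorphism is a Chow-theoretic form of dimensional reduction [Da].
- The resolutions are modelled on monads [Ba] and on algebraic surgery [Ra].
- The double cover is an analogue for shtukas of the metaplectic gerbe carrying Lysenko's theta sheaf [Ly], and Proposition 1.2.2 is an analogue of Kudla's splitting [Ku2].
- The use of transverse Lagrangians and their Gauss sums in §6.3 and §7.2 comes from [FYZ3].

### 1.5. Outline

§3 treats Artin–Schreier covers and §4 constructs resolutions. §5 defines the theta class, and §6 computes it in the presence of a Lagrangian. §7 proves the results of §1.2.

## 2. Notation and conventions

### 2.1. Spaces and bundles

Schemes are quasi-projective over $k$, and geometric points are $\bar k$-points. Products of $S$-schemes are taken over $S$. Let $\pi:X_S\to S$ be the projection.

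For a vector bundle $\mathcal V$ on $X_S$, put $\mathcal V^\vee=\mathcal Hom(\mathcal V,\omega)$ and ${}^\tau\mathcal V=(1\times\mathrm{Frob}_S)^*\mathcal V$. Let $\chi(\mathcal V)$ be its fibrewise Euler characteristic.

We identify a vector bundle $U$ on $S$ with its total space, and write $F:U\to F^*U$ for the relative Frobenius. Two sub-bundles *meet cleanly* if their sum is a sub-bundle.

### 2.2. Forms

A *symplectic bundle* is a vector bundle on $X_S$ with a perfect alternating $\omega$-valued pairing. Its *reduction* by an isotropic sub-bundle $\mathcal I$ is $\mathcal I^\perp/\mathcal I$. An *orthogonal bundle* is a vector bundle on $S$ with a nondegenerate quadratic form $Q$, whose polar form is denoted $B$. A bar negates a form.

If an orthogonal bundle $E$ has even rank, the two families of Lagrangians in its fibres form a $\{\pm1\}$-torsor $\mathrm{or}(E)$. Its sections are called *orientations*, and they multiply under direct sums. A Lagrangian sub-bundle $\Lambda$ gives an orientation $[\Lambda]$, and pointwise
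$$[\Lambda']=(-1)^{\dim\Lambda/(\Lambda\cap\Lambda')}[\Lambda].$$

### 2.3. Chow groups

Coefficients lie in a ring $R\subset\overline{\mathbf Q}$ containing $1/p$ and $\zeta_p$. Let $A^*(S)$ be the operational Chow ring [Fu, Ch. 17]. We use three standard facts.

(a) Pullback along a torsor under a vector bundle is bijective on $\mathrm{CH}_*$ and on $A^*$. Every scheme has such a torsor which is affine (Jouanolou).

(b) $A^0(S)$ is the ring of locally constant $R$-valued functions.

(c) If $\mathbf Q\subset R$ and $S'\to S$ is proper and surjective, then $A^*(S)$ is the equalizer of $A^*(S')\rightrightarrows A^*(S'\times_SS')$ [Ki].

A *cover* is a composite of proper surjections and torsors under vector bundles. By (a) and (c), $A^*$ is a sheaf for covers when $\mathbf Q\subset R$.

For a stack $\mathcal S$, put $\mathrm{CH}^j(\mathcal S;R)=\varprojlim_{S\to\mathcal S}A^j(S)$. The stacks $\mathrm{Sht}^r_{U(n)}$ and $\widetilde{\mathcal S}$ are smooth, and their quasi-compact open substacks are quotients of quasi-projective schemes by linearized actions. For them this group is the inverse limit of the usual Chow groups of those open substacks [EG2, Propositions 4 and 19], as in [FK, §10.3.2].

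## 3. Gaussian cycles

In this section we prove the Thom isomorphism and a formula for its inverse.

### 3.1. Artin–Schreier covers

For a function $w$ on $Y$, let $Y_w=\{t-t^q=w\}\subset Y\times\mathbf A^1$. Let $\mathrm{CH}_*(Y,w)$ be the largest quotient of $\mathrm{CH}_*(Y_w)$ on which translation by $a\in k$ acts as $\psi(a)$. Taking this quotient is exact, since $p$ is invertible.

A *primitive* of $w$ is a function $f$ with $f-f^q=w$. A proper map $h:Y'\to Y$ and a primitive $f$ of $w\circ h$ give a map $(h,f)_*:\mathrm{CH}_*(Y')\to\mathrm{CH}_*(Y,w)$.

**Lemma 3.1.1.** *Let $\Lambda$ be a vector bundle on $Y$, and let $c$ be a section of $\Lambda^*$ with zero scheme $Z$. Pulling back to $\Lambda|_Z$ and pushing forward with the primitive $0$ gives an isomorphism*
$$\varrho:\mathrm{CH}_*(Z)\to\mathrm{CH}_{*+\operatorname{rk}\Lambda}(\Lambda,\langle\cdot,c\rangle).$$

*Proof.* Over $Z$ the cover is $\Lambda|_Z\times k$. Over $Y\smallsetminus Z$ it is a torsor under $\ker c$ over $(Y\smallsetminus Z)\times\mathbf A^1$, equivariantly for $k$. By homotopy invariance, $k$ acts trivially on the higher Chow groups of this open part, so their $\psi$-parts vanish. Now apply the localization sequence [Bl]. ∎

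### 3.2. The invariant of a Gaussian cycle

Let $E$ be an orthogonal bundle of rank $2e$ on $S$. A *Gaussian cycle* in $E$ is a triple $\mathbf Y=(Y,h,f)$, where $Y$ is flat over $S$ of some relative dimension $\delta$, the $S$-map $h:Y\to E$ is proper, and $f$ is a primitive of $Q\circ h$. It defines
$$\mathbf Y_*:\mathrm{CH}_*(S)\to\mathrm{CH}_{*+\delta}(E,Q),\qquad z\mapsto(h,f)_*(z|_Y).$$
Products of Gaussian cycles are formed by adding the primitives.

A Lagrangian sub-bundle $\Lambda$ is a Gaussian cycle with $f=0$, and $\Lambda_*$ is bijective. Indeed, by (a) we may assume that $S$ is affine. Then $E=\Lambda\oplus\Lambda^*$, and Lemma 3.1.1 applies with $Y=\Lambda^*$.

These maps exist after any base change. They commute with proper pushforward, flat pullback and Gysin maps. We therefore obtain a class
$$I_\Lambda(\mathbf Y):=\Lambda_*^{-1}\circ\mathbf Y_*\in A^{e-\delta}(S).$$

**Lemma 3.2.1.** *Let $\mathbf Y,\mathbf Y'$ be Gaussian cycles in $E,E'$, and let $\Lambda\subset E$ be Lagrangian.*

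1. *For any Lagrangian $\Lambda''\subset E\oplus E'$, we have $I_{\Lambda''}(\mathbf Y\times\mathbf Y')=I_{\Lambda''}(\Lambda\times\mathbf Y')\,I_\Lambda(\mathbf Y)$. In particular $I_{\Lambda\oplus\Lambda'}(\mathbf Y\times\mathbf Y')=I_{\Lambda'}(\mathbf Y')\,I_\Lambda(\mathbf Y)$ for Lagrangian $\Lambda'\subset E'$.*
2. *For Lagrangian $\Lambda'\subset E$, we have $I_\Lambda(\Lambda')=[\Lambda']/[\Lambda]$.*

*Proof.* (1) The map $(\mathbf Y\times\mathbf Y')_*$ is $\mathbf Y_*$ followed by a map depending only on $\mathbf Y'$: pull back to $E_Q\times Y'$, and push forward along $(v,t,y')\mapsto(v,h'(y'),t+f'(y'))$. Substituting $\mathbf Y_*=\Lambda_*\circ I_\Lambda(\mathbf Y)$ gives the first formula. Applying it to each factor in turn gives the second.

(2) By (b) we may work at a geometric point. There $(E,\Lambda,\Lambda')$ is a sum of hyperbolic planes. By (1) we reduce to the case where $Q=xy$ and $\Lambda,\Lambda'$ are the two axes. On the surface $t-t^q=xy$, the divisor of $t$ is $\Lambda+\Lambda'$. ∎

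Thus, if $E$ has a Lagrangian sub-bundle $\Lambda$, an orientation $o$ determines $I_o(\mathbf Y):=(o/[\Lambda])\,I_\Lambda(\mathbf Y)$, independently of $\Lambda$.

### 3.3. Localization

Let $E=\Lambda\oplus\Lambda^*$, with $Q(\lambda,\xi)=\langle\lambda,\xi\rangle$. Suppose given:

- a closed subscheme $K\subset\Lambda^*$, smooth over $S$ and containing the zero section;
- a flat $S$-scheme $U$ with a proper map $a:U\to\Lambda$, such that $U\times K$ has relative dimension $\operatorname{rk}\Lambda$;
- a primitive $g$ of $\langle a(u),\xi\rangle$ on $U\times K$;
- a smooth $S$-scheme $N$, a map $b:N\to\Lambda$, a proper map $c:N\to K$, and a primitive $f$ of $\langle b,c\rangle$.

Put $\kappa=I_\Lambda(U\times K,a\times1,g)\in A^0(S)$ and $Z=c^{-1}(0)$. On $Z$ the function $f$ is locally constant with values in $k$. Let $0^!$ be the refined Gysin map of the zero section $S\to K$.

**Lemma 3.3.1.** *For $\mathbf Y=\big(U\times N,\ (a+b,c),\ g(u,c(y))+f(y)\big)$, we have*
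$$I_\Lambda(\mathbf Y)\cap z=\kappa\cdot\mathrm{pr}_*\big(\psi(f)\,0^!(z|_N)\big).$$

*Proof.* Apply Lemma 3.1.1 over $K$. It gives $(a\times1,g)_*(z|_{U\times K})=\varrho(z')$ for a unique $z'\in\mathrm{CH}_*(S)$. Pushing forward to $E$ shows that $z'=\kappa z$.

Apply the refined Gysin map of the local complete intersection morphism $c$. Gysin maps commute with each other [Fu, §§6.4, 6.6], so $c^!z=0^!(z|_N)$. We get
$$\big(a\times1,\ g(u,c(y))\big)_*(z|_{U\times N})=\kappa\,\varrho\big(0^!(z|_N)\big)\quad\text{in }\mathrm{CH}_*(\Lambda\times N,\langle\cdot,c\rangle).$$
Next apply the automorphism $(\lambda,y,t)\mapsto(\lambda+b(y),y,t+f(y))$ of the Artin–Schreier cover. It takes $\varrho(z'')$ to $\varrho(\psi(f)z'')$. Finally, push forward along $1\times c$. ∎

**Example 3.3.2.** Take $U=S$, $a=g=0$ and $K=\Lambda^*$. Then $\kappa=(-1)^{\operatorname{rk}\Lambda}$ by Lemma 3.2.1(2). This case gives two computations over a point.

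1. Let $Q=x_1^2-x_2^2$, $h(x)=(x,x^q)$ and $f=x^2$. For the diagonal $\Delta$, the scheme $Z$ is $\{x=x^q\}$. So $I_\Delta=\gamma$.
2. Let $Q=\lambda_1\xi_1+\lambda_2\xi_2$, $h(u,\xi)=(u,u^q,\xi,-\xi^q)$ in the coordinates $(\lambda_1,\lambda_2,\xi_1,\xi_2)$, and $f=u\xi$. For $\Lambda'=\{\lambda_1=\xi_2=0\}$, the scheme $Z$ is the origin with multiplicity $q$, so $I_{\Lambda'}=q$. Hence $I_\Lambda=-q$ for $\Lambda=\{\xi_1=\xi_2=0\}$.

## 4. Resolutions of symplectic bundles

In this section we present symplectic bundles as reductions of acyclic ones.

### 4.1. Acyclic bundles

Let $\mathcal A$ be a symplectic bundle which is *acyclic*, meaning $R\pi_*\mathcal A=0$. A sub-bundle $\mathcal I$ has no sections on fibres. So $H(\mathcal I):=R^1\pi_*\mathcal I$ is a vector bundle, compatible with base change. The boundary map identifies it with $\pi_*(\mathcal A/\mathcal I)$, and we write $x^+$ for the section corresponding to $x$.

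If $\mathcal I$ is isotropic, Serre duality defines a bilinear form $B(x,y)=\langle x^+,y\rangle$ on $H(\mathcal I)$. To check symmetry, take $S$ affine and cover $X$ by two affine opens $X_\pm$. Each section of $\mathcal A$ on the overlap is uniquely $x_++x_-$, with $x_\pm$ regular on $X_\pm$. Let $(x,y)\in H^1(\omega)=\mathcal O(S)$ be the class of the pairing of two such sections. For sections of $\mathcal I$,
$$B(x,y)=(x_+,y_-),\qquad B(x,y)-B(y,x)=(x,y)=0.$$
Put $Q(x)=\frac12B(x,x)$. Inclusions of isotropic sub-bundles induce maps that preserve $Q$. If $\mathcal I$ is Lagrangian, then $Q$ is nondegenerate.

**Lemma 4.1.1.** *If Lagrangian sub-bundles $\mathcal J,\mathcal J'\subset\mathcal A$ meet cleanly in $\mathcal C$, then $H(\mathcal C)$ is a Lagrangian sub-bundle of $H(\mathcal J)\oplus\overline{H(\mathcal J')}$.*

*Proof.* It is isotropic. The exact sequence $0\to\mathcal C\to\mathcal J\oplus\mathcal J'\to\mathcal C^\perp\to0$ shows that it is a sub-bundle, with quotient $H(\mathcal C^\perp)=\pi_*\mathcal C^\vee=H(\mathcal C)^*$. ∎

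### 4.2. Resolutions

A *resolution* of a symplectic bundle $\mathcal M$ is a pair $\rho=(\mathcal A,\mathcal I)$, with $\mathcal A$ acyclic and $\mathcal I$ isotropic, together with an isometry $\mathcal I^\perp/\mathcal I\cong\mathcal M$. Sums and reductions of resolved bundles inherit resolutions. A *stabilization* of $\rho$ is $\rho\oplus\zeta$, where $\zeta$ resolves $0$. A *homotopy* is a resolution of $\mathcal M$ over $S\times\mathbf A^1$.

**Lemma 4.2.1.** *Any two resolutions $\rho,\rho'$ of $\mathcal M$ have homotopic stabilizations.*

*Proof.* The sum $\rho\oplus\bar\rho\oplus\rho'$ resolves $\mathcal M\otimes k^3$, where $k^3$ has the bilinear form $\mathrm{diag}(1,-1,1)$. Put
$$\ell_t=(1-t^2,\ 1+t^2,\ 2t),\qquad v_t=(-t,t,1).$$
Then $\ell_t$ is isotropic and nowhere zero, and $v_t\in\ell_t^\perp$ has norm $1$. Reduce by $\mathcal M\otimes\ell_t$, and identify the result with $\mathcal M$ using $v_t$. At $t=0$ we obtain a stabilization of $\rho'$. At $t=-1$ we have $\ell_t=(0,2,-2)$ and $v_t\equiv(1,0,0)$ modulo $\ell_t$, so we obtain a stabilization of $\rho$. ∎

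**Lemma 4.2.2.** *If $S$ is affine and $\mathcal M$ has a Lagrangian sub-bundle $\mathcal L$, then $\mathcal M$ has a resolution.*

*Proof.* The bundle $\mathcal M$ is the twist $\mathcal M(\mathcal L,e)$ of $\mathcal L\oplus\mathcal L^\vee$ by a class $e\in H^1(\mathrm{Sym}^2\mathcal L\otimes\omega^{-1})$. Choose a nonzero acyclic bundle $\mathcal K$ on $X$, by pushing forward an acyclic line bundle from a constant field extension. For an ample $\mathcal O(1)$ and $j\gg0$, there are a sub-bundle inclusion and a surjection
$$\mathcal L\hookrightarrow\mathcal L_1=\mathcal O(j)^{\oplus a}\twoheadleftarrow\mathcal L_2=\mathcal K^{\oplus b}.$$
Push $e$ forward to a class $e_1$. Lift $e_1$ to a class $e_2$, using the vanishing of $H^2$ on $X_S$.

Then $\mathcal M$ is the reduction of $\mathcal M(\mathcal L_1,e_1)$ by $(\mathcal L_1/\mathcal L)^\vee$. In turn $\mathcal M(\mathcal L_1,e_1)$ is the reduction of $\mathcal M(\mathcal L_2,e_2)$ by $\ker(\mathcal L_2\to\mathcal L_1)$. This last bundle is acyclic, because $\mathcal L_2$ and $\mathcal L_2^\vee$ are. ∎

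For affine $S$, write $\mathcal M\sim\mathcal M'$ if $\mathcal M\oplus\overline{\mathcal M'}$ has a resolution. This relation is reflexive by Lemma 4.2.2, and transitive by reduction along a diagonal. It is an equivalence relation compatible with sums.

### 4.3. Existence

**Proposition 4.3.1.** *Every symplectic bundle $\mathcal M$ has a resolution étale locally on $S$. It also has a resolution after pullback along a cover of $S$.*

*Proof.* We may assume that $S$ is affine, and lies over a finite extension of $k$ where $X$ has a point $x$ and an acyclic line bundle $\mathcal K$.

*Step 1: a family of modifications.* We have $h^0(\mathcal K(x))=1$ and $h^1(\mathcal K(x))=0$. A nonzero section of $\mathcal K(x)$ induces a surjection $\mathrm{Ext}^1(\mathcal K(x),\mathcal M)\to H^1(\mathcal M)$. Lifting generators of $H^1(\mathcal M)$, we get an extension
$$0\to\mathcal M\to\mathcal M_1\to\mathcal K(x)^{\oplus a}\to0\qquad\text{with }H^1(\mathcal M_1)=0.$$
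Put $\mathcal B=(\mathcal K(x)^{\oplus a})^\vee$. On $X_+\cap X_-$, a cocycle for this extension lifts to a unipotent isometry of $\mathcal B\oplus\mathcal M\oplus\mathcal B^\vee$. Gluing gives a symplectic bundle $\mathcal M'\supset\mathcal B$ with reduction $\mathcal M$ and with $\mathcal M'/\mathcal B=\mathcal M_1$. It suffices to resolve $\mathcal M'$.

Let $\mathcal M^+=\mathcal M'+\mathcal B(x)$, and let $\mathcal M^-\subset\mathcal M'$ be its dual lattice. Since $\mathcal B(x)$ is acyclic, $H^1(\mathcal M^+)=0$. The quotient $W=\mathcal M^+/\mathcal M^-$ is killed by the ideal of $x$. The residue pairing makes it a symplectic vector bundle of rank $2a$ on $S$.

The preimage of a Lagrangian $L\subset W$ is a symplectic bundle $\mathcal M_L$, and $\mathcal M'=\mathcal M_{L_0}$ for some $L_0$. This family has two properties.

- By the residue theorem and duality, $L_\infty=H^0(\mathcal M^+)$ is a Lagrangian sub-bundle of $W$. If $L$ is complementary to $L_\infty$, then $\mathcal M_L$ is acyclic. Such an $L$ exists because $S$ is affine.
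- If $L$ and $L'$ meet cleanly, the preimage of $L\cap L'$ is a Lagrangian sub-bundle of $\mathcal M_L\oplus\overline{\mathcal M_{L'}}$. Hence $\mathcal M_L\sim\mathcal M_{L'}$.

Étale locally, some $L$ is complementary to both $L_0$ and $L_\infty$. This proves the first assertion.

*Step 2: connecting two Lagrangians.* It remains to show that $\mathcal M_L\sim\mathcal M_{L'}$ after a cover, for any $L,L'$. We may assume that $S$ is integral.

Over the function field, join $L$ to $L'$ by a chain of Lagrangians whose consecutive members meet in codimension one. After a projective birational modification, the members and these intersections extend to sub-bundles. Consecutive members then coincide along an effective Cartier divisor. After normalizing $S$ in a finite extension containing square roots of local equations, each of these divisors is twice an effective Cartier divisor. Use (a) to make $S$ affine again.

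We treat one link of the chain. Reducing $W$ by the intersection, we may assume that $W$ has rank two, and that $L,L'$ are lines which coincide along $2D$. Put $W'=L(D)\oplus L'(D)$, a second self-dual lattice in the generic fibre of $W$. Near a point of $D=\{\tau=0\}$, there is a basis $e,f$ of $W$ such that
$$L=\langle e\rangle,\quad L'=\langle e+\tau^2f\rangle,\quad W'=\langle e/\tau,\tau f\rangle,\quad W\cap W'=\langle e,\tau f\rangle .$$
These formulas show that $\Delta=W\cap W'$ is a Lagrangian sub-bundle of $W\oplus\overline{W'}$, and that it meets $L\oplus L(D)$ cleanly. By symmetry it also meets $L'\oplus L'(D)$ cleanly.

Realize $\overline{W'}$ as $\mathcal H^+/\mathcal H^+(-x)$, where $\mathcal H^+=\big(L(D)\boxtimes\mathcal O(x)\big)\oplus\big(L'(D)\boxtimes\omega\big)$. Both $\mathcal H_{L(D)}$ and $\mathcal H_{L'(D)}$ are hyperbolic, hence equivalent to $0$. Therefore
$$\mathcal M_L\sim\mathcal M_L\oplus\mathcal H_{L(D)}\sim(\mathcal M\oplus\mathcal H)_\Delta\sim\mathcal M_{L'}\oplus\mathcal H_{L'(D)}\sim\mathcal M_{L'}.\qquad∎$$

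## 5. The theta class

In this section we attach a Chow class to an oriented symplectic shtuka.

### 5.1. Symplectic shtukas

**Definition 5.1.1.** A *symplectic shtuka* $\mathcal M_\bullet$ of length $l\ge1$ over $S$ consists of symplectic bundles $\mathcal M_0,\dots,\mathcal M_l={}^\tau\mathcal M_0$ and Lagrangian sub-bundles $\mathcal M_i^\flat\subset\mathcal M_{i-1}\oplus\overline{\mathcal M_i}$. We require both projections from $\mathcal M_i^\flat$ to be injective maps of sheaves on every geometric fibre. The *degree* is $d=-\sum_i\chi(\mathcal M_i^\flat)$. We always assume that $d$ is even.

**Lemma 5.1.2.** *Let $U_0,\dots,U_l=F^*U_0$ and $E_1,\dots,E_l$ be vector bundles on $S$. Let $\alpha_i:U_{i-1}\to E_i$ and $\beta_i:U_i\to E_i$ be linear maps, with each $\beta_i$ injective on fibres. Then*
$$h:\bigoplus_{0\le i<l}U_i\to\bigoplus_iE_i,\qquad h(u)_i=\alpha_iu_{i-1}+\beta_iu_i,\quad\text{where }u_l:=Fu_0,$$
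*is finite.*

*Proof.* Locally choose left inverses of the $\beta_i$. They express $u_1,\dots,u_{l-1}$ and $Fu_0$ linearly in $h(u)$ and $u_0$. So the coordinates of $u_0$ generate the source over the target, and their $q$-th powers are polynomials of degree at most one in them. ∎

A *resolution* $\rho$ of $\mathcal M_\bullet$ consists of resolutions $(\mathcal A_i,\mathcal I_i)$ of $\mathcal M_i$ for $0\le i<l$. For $i=l$ we use the Frobenius twist of the one for $i=0$.

Let $\mathcal A_i^\flat\subset\mathcal A_{i-1}\oplus\overline{\mathcal A_i}$ be the preimage of $\mathcal M_i^\flat$ in $\mathcal I_{i-1}^\perp\oplus\mathcal I_i^\perp$. It is Lagrangian. Put
$$U_i=H(\mathcal I_i),\qquad U=\bigoplus_{0\le i<l}U_i,\qquad E_i=H(\mathcal A_i^\flat),\qquad E_\rho=\bigoplus_iE_i .$$
The inclusions give maps $\alpha_i+\beta_i:U_{i-1}\oplus\overline{U_i}\to E_i$ that preserve $Q$. Moreover,
$$R\pi_*\mathcal M_i\cong[U_i\xrightarrow{B}U_i^*],\qquad R\pi_*\mathcal M_i^\flat\cong[U_{i-1}\oplus U_i\to E_i].\tag{5.1}$$
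Thus $\operatorname{rk}E_\rho=2\operatorname{rk}U+d$.

At a geometric point, $\ker\beta_i=H^0(\mathcal A_i^\flat/\mathcal I_i)$. This vanishes, because $\mathcal A_i^\flat/\mathcal I_i$ injects into $\mathcal A_{i-1}$. So the map $h$ of Lemma 5.1.2 is finite. Also,
$$Q(h(u))=\sum_i\big(Q(u_{i-1})-Q(u_i)\big)=Q(u_0)-Q(u_0)^q .$$
We have obtained a Gaussian cycle $\mathbf Y_\rho=(U,h,Q(u_0))$ in $E_\rho$.

### 5.2. Orientations

Let $\zeta$ be a resolution of the zero shtuka, and write $T_i$ for its bundles $U_i$. They are nondegenerate, and $E_\zeta=\bigoplus_i(T_{i-1}\oplus\overline{T_i})$.

Étale locally, choose a basis $e_a$ of $T_0$ in which $Q=\sum x_a^2$. Let $\phi:T_0\to F^*T_0$ be the linear isometry $e_a\mapsto F^*e_a$. Let $D_\zeta\subset E_\zeta$ be the sum of the graph of $\phi$ and the diagonals of the $T_i$ for $0<i<l$.

Changing the basis multiplies $\phi$ by an isometry of determinant one. So $o_\zeta=[D_\zeta]$ is a global orientation, and $o_{\zeta\oplus\zeta'}=o_\zeta o_{\zeta'}$. By Lemma 3.2.1 and Example 3.3.2(1), at every geometric point
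$$I_{o_\zeta}(\mathbf Y_\zeta)=\gamma^{\operatorname{rk}T_0}.\tag{5.2}$$

Multiplication by $o_\zeta$ identifies $\mathrm{or}(E_\rho)$ with $\mathrm{or}(E_{\rho\oplus\zeta})$. A homotopy also identifies the torsors at its two ends, since $\{\pm1\}$-torsors are $\mathbf A^1$-invariant. By Lemma 4.2.1, these moves connect any two resolutions.

**Lemma 5.2.1.** *The resulting identification $\mathrm{or}(E_\rho)\cong\mathrm{or}(E_{\rho'})$ does not depend on the sequence of moves.*

*Proof.* We may work at a geometric point. Write $\lambda=\det R\pi_*$. By (5.1), we have $\lambda(\mathcal M_i)\cong(\det U_i)^2$, and hence
$$\det E_\rho\cong\lambda(\mathcal M_0)^{(q+1)/2}\otimes\bigotimes_{0<i<l}\lambda(\mathcal M_i)\otimes\bigotimes_i\lambda(\mathcal M_i^\flat)^{-1}.$$
The line on the right does not depend on $\rho$. An orientation determines the generator $e_1\wedge f_1\wedge e_2\wedge f_2\wedge\cdots$ of $\det E_\rho$, for any hyperbolic basis in which the $e_a$ span a Lagrangian of the given family. Thus $\mathrm{or}(E_\rho)$ embeds in this fixed line.

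The embedding is constant along a homotopy, because units on $\mathbf A^1$ are constant. A stabilization adds acyclic summands to the complexes (5.1). In bases of the $T_i$ with $Q=\sum x_a^2$, these summands and $D_\zeta$ are given by standard matrices. So the stabilization multiplies the embedding by a constant $c(\mathbf u,\mathbf u')$ that depends only on the rank vectors $\mathbf u=(\operatorname{rk}U_i)_i$ before and $\mathbf u'$ after.

These constants multiply under successive stabilizations. By Lemma 4.2.1, the finitely many rank vectors in a closed sequence of moves have a common stabilization $\mathbf u^*$. Then $c(\mathbf u,\mathbf u')=c(\mathbf u,\mathbf u^*)/c(\mathbf u',\mathbf u^*)$, so the product around the sequence is $1$. ∎

Resolutions exist étale locally, so the torsors $\mathrm{or}(E_\rho)$ glue to a torsor $\mathrm{or}(\mathcal M_\bullet)$ on $S$. It is compatible with base change and with direct sums. Its sections are called *orientations* of $\mathcal M_\bullet$.

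### 5.3. Construction

If $E_\rho$ has a Lagrangian sub-bundle and $o$ is an orientation of $\mathcal M_\bullet$, put
$$\Theta_\rho(o)=\gamma^{-\operatorname{rk}U_0}\,I_o(\mathbf Y_\rho)\in A^{d/2}(S).$$

**Lemma 5.3.1.** *If $E_\rho$ and $E_{\rho\oplus\zeta}$ both have Lagrangian sub-bundles, then $\Theta_{\rho\oplus\zeta}(o)=\Theta_\rho(o)$.*

*Proof.* We have $\mathbf Y_{\rho\oplus\zeta}=\mathbf Y_\rho\times\mathbf Y_\zeta$. By Lemma 3.2.1(1), the two invariants differ by a factor in $A^0(S)$. By (b) and (5.2), this factor is $\gamma^{\operatorname{rk}T_0}$. ∎

**Theorem 5.3.2.** *Suppose $\mathbf Q\subset R$. There is a unique way to assign a class $\Theta(\mathcal M_\bullet,o)\in A^{d/2}(S)$ to every oriented symplectic shtuka, compatibly with base change, so that $\Theta=\Theta_\rho$ whenever the latter is defined. The class changes sign with $o$, and is multiplicative for direct sums.*

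*Proof.* The Lagrangian Grassmannian of $E_\rho$ is proper and surjective over $S$. By Lemma 3.2.1(2) and (c), the class $\Theta_\rho$ defined on it descends to $S$. So $\Theta_\rho$ is now defined for every $\rho$.

It is invariant under stabilization by Lemma 5.3.1, applied on a cover. It is invariant under homotopy by (a). By Lemma 4.2.1 it is therefore independent of $\rho$.

Resolutions exist on a cover by Proposition 4.3.1, so a second descent defines $\Theta$ in general. Uniqueness and the last two assertions may be checked on a cover, where they follow from the definition and Lemma 3.2.1(1). ∎

**Example 5.3.3.** If all the $\mathcal M_i$ are acyclic, we may take $U=0$. Lemma 3.3.1 then gives $\Theta=c_{d/2}(\Lambda)$ for any Lagrangian $\Lambda\subset\bigoplus_iR^1\pi_*\mathcal M_i^\flat$ with $[\Lambda]=o$. This is the Edidin–Graham Euler class.

## 6. Fourier expansion

In this section we express the theta class through special cycles.

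### 6.1. Polarizations

A *polarization* of $\mathcal M_\bullet$ consists of Lagrangian sub-bundles $\mathcal L_i\subset\mathcal M_i$, with $\mathcal L_l={}^\tau\mathcal L_0$, subject to one condition. Writing $\mathcal V_i=\mathcal M_i/\mathcal L_i$, the image $\mathcal V_i^\flat$ of $\mathcal M_i^\flat$ in $\mathcal V_{i-1}\oplus\mathcal V_i$ must be a sub-bundle of rank $\operatorname{rk}\mathcal V_i$. Both projections from $\mathcal V_i^\flat$ are then injective on geometric fibres, since they are generically surjective.

Write $\Gamma(\mathcal V)$ for the derived vector bundle of $R\pi_*\mathcal V$. The *special cycle* $\mathcal Z$ is the derived scheme classifying points $v_i\in\Gamma(\mathcal V_i)$ for $0\le i<l$, together with points of $\Gamma(\mathcal V_i^\flat)$ lying over $(v_{i-1},v_i)$, where $v_l=Fv_0$. Put
$$\mathfrak q=-\tfrac12\langle v_0,\partial v_0\rangle,$$
where $\partial:\pi_*\mathcal V_0\to R^1\pi_*\mathcal L_0$ is the boundary map.

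We will see that $\mathrm{pr}:\mathcal Z\to S$ is finite and quasi-smooth, and that $\mathfrak q$ is locally constant with values in $k$. Using the virtual pullback $\mathrm{pr}^!$ of [Ma], which is defined integrally, we set
$$\Sigma(\mathcal L_\bullet)\cap z=\mathrm{pr}_*\big(\psi(\mathfrak q)\,\mathrm{pr}^!z\big).$$

Choose a resolution $\rho$. Let $\mathcal J_i\subset\mathcal A_i$ be the preimage of $\mathcal L_i$, and put $N_i=H(\mathcal J_i)$ and $N=\bigoplus_{0\le i<l}N_i$. Let $\iota:U_i\to N_i$ be the natural map. The pairs $(\overline{\mathcal A_i},\mathcal J_i)$ form a resolution $\zeta_{\mathcal L}$ of zero.

The Lagrangians $\mathcal A_i^\flat$ and $\mathcal J_{i-1}\oplus\mathcal J_i$ meet cleanly, say in $\mathcal J_i^\flat$. By Lemma 4.1.1,
$$\Lambda_i=H(\mathcal J_i^\flat)\subset E_i\oplus\overline{N_{i-1}}\oplus N_i$$
is Lagrangian. Thus $\Lambda=\bigoplus\Lambda_i$ is a Lagrangian in $E_{\rho\oplus\zeta_{\mathcal L}}$. Define
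$$o_{\mathcal L}=\epsilon^{\operatorname{rk}U_0}(-1)^{\operatorname{rk}\Lambda-\operatorname{rk}U}[\Lambda].\tag{6.1}$$

**Lemma 6.1.1.** *The orientation $o_{\mathcal L}$ of $\mathcal M_\bullet$ is independent of $\rho$.*

*Proof.* It is constant along homotopies. Now stabilize $\rho$ by $\zeta$, and put $T=\bigoplus_{0\le i<l}T_i$. The prefactor in (6.1) is multiplied by $\epsilon^{\operatorname{rk}T_0}(-1)^{\operatorname{rk}T}$.

The resolution $\zeta_{\mathcal L}$ acquires the summand $\bar\zeta$, and $\Lambda$ acquires the diagonal $\Delta\subset E_\zeta\oplus E_{\bar\zeta}$, of rank $2\operatorname{rk}T$. Using the basis $\sqrt{-1}\,e_a$, we see that the isometry defining $D_{\bar\zeta}$ is $\epsilon\phi$. So $\Delta\cap(D_\zeta\oplus D_{\bar\zeta})$ has dimension $\operatorname{rk}T$ if $\epsilon=1$, and $\operatorname{rk}T-\operatorname{rk}T_0$ otherwise. Hence $[\Delta]=\epsilon^{\operatorname{rk}T_0}(-1)^{\operatorname{rk}T}o_\zeta o_{\bar\zeta}$, and the two changes cancel. ∎

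### 6.2. The expansion

**Theorem 6.2.1.** *For any $R$ and any resolution $\rho$,*
$$\Theta_{\rho\oplus\zeta_{\mathcal L}}(o_{\mathcal L})=\gamma^{-\chi(\mathcal V_0)}\,\Sigma(\mathcal L_\bullet).$$
*Consequently, if $\mathbf Q\subset R$, every polarized symplectic shtuka satisfies $\Theta(\mathcal M_\bullet,o_{\mathcal L})=\gamma^{-\chi(\mathcal V_0)}\Sigma(\mathcal L_\bullet)$.*

*Proof.* By (a) we may assume that $S$ is affine. Then $\rho$ exists by Lemma 4.2.2, and we can write $E_{\rho\oplus\zeta_{\mathcal L}}=\Lambda\oplus\Lambda^*$. We will apply Lemma 3.3.1.

*Step 1: the Gaussian cycle.* Its source is $U\times N$. In coordinates $(u,x)$, its map and primitive are
$$(\alpha_iu_{i-1}+\beta_iu_i,\ x_{i-1},\ x_i)_i\qquad\text{and}\qquad Q(u_0)-Q(x_0).$$
Substitute $x_i=y_i+\iota u_i$. The map becomes $a(u)+(0,y_{i-1},y_i)_i$, where $a:U\to\Lambda$ is induced by the natural maps $U_{i-1}\oplus U_i\to\Lambda_i$. Write the second term as $(b(y),c(y))\in\Lambda\oplus\Lambda^*$. The primitive becomes $-B(y_0,\iota u_0)-Q(y_0)$. The function $f=-Q(y_0)$ is a primitive of $\langle b,c\rangle$.

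For $\xi_i\in\Lambda_i^*$, let $\xi_i'$ and $\xi_i''$ be its restrictions to $U_{i-1}$ and $U_i$. Define $K\subset\Lambda^*$ by the equations
$$\xi_i''+\xi_{i+1}'=0\quad(0<i<l),\qquad \xi_l''+F\xi_1'=0 .$$
Each map $U_i\to\Lambda_i$ is injective on fibres, because $\beta_i$ factors through it. So $a$ is finite by Lemma 5.1.2. Since $dF=0$, the differential of the equations is triangular with surjective diagonal blocks. So $K$ is smooth of relative dimension $\operatorname{rk}\Lambda-\operatorname{rk}U$.

On $U\times K$, the function $g=\xi_1'(u_0)$ is a primitive of $\langle a(u),\xi\rangle$. We have $c(y)_i'=-\iota^*y_{i-1}$ and $c(y)_i''=\iota^*y_i$. Thus $c$ maps $N$ to $K$, and $g(u,c(y))=-B(y_0,\iota u_0)$.

*Step 2: the special cycle.* Consider the exact sequences
$$0\to\mathcal V_i\to\mathcal A_i/\mathcal J_i\to\mathcal A_i/\mathcal I_i^\perp\to0,$$
$$0\to\mathcal V_i^\flat\to\mathcal A_{i-1}/\mathcal J_{i-1}\oplus\mathcal A_i/\mathcal J_i\to(\mathcal A_{i-1}\oplus\overline{\mathcal A_i})/(\mathcal J_i^\flat)^\perp\to0 .$$
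Quotients of acyclic bundles have no $R^1\pi_*$. So $\Gamma(\mathcal V_i)$ is the derived kernel of $\iota^*:N_i\to U_i^*$, and $\Gamma(\mathcal V_i^\flat)$ is the derived kernel of the component $N_{i-1}\oplus N_i\to\Lambda_i^*$ of $c$. These descriptions are compatible with the projections and with $F$. In particular $\chi(\mathcal V_0)=\operatorname{rk}N_0-\operatorname{rk}U_0$.

Now form the derived limit that defines $\mathcal Z$, separately on the sources and on the targets of these maps. The results are $N$ and $K$. So $\mathcal Z$ is the derived fibre of $c:N\to K$ over zero. It is quasi-smooth, with $\mathrm{pr}^!z=0^!(z|_N)$. On $\mathcal Z$ we have $y_0^+=v_0$, so $f=\mathfrak q$.

The map $N_i\to\Lambda_i^*$ is injective on fibres, since $\mathcal V_i^\flat$ has no nonzero section of the form $(0,v)$. So $c$ is finite by Lemma 5.1.2. Lemma 3.3.1 now gives
$$I_\Lambda(\mathbf Y_{\rho\oplus\zeta_{\mathcal L}})=\kappa\,\Sigma(\mathcal L_\bullet).$$

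*Step 3: the constant.* We claim that $\kappa=(-1)^{\operatorname{rk}\Lambda-\operatorname{rk}U}q^{\operatorname{rk}U_0}$.

The constant $\kappa$ is defined for any linear maps $U_{i-1}\to\Lambda_i\leftarrow U_i$ in which the second is injective. For fixed ranks, these data form a connected open subset of an affine space. By (b), $\kappa$ therefore depends only on the ranks. Adding a line to some $\Lambda_i$ multiplies $\kappa$ by $-1$, by Lemma 3.2.1. So it suffices to treat $\Lambda_i=U_{i-1}\oplus U_i$.

In that case the Gaussian cycle $U\times K$ is a product. Each index $0<i<l$ contributes a Lagrangian $\{(u,u,\xi,-\xi)\}$, with invariant $(-1)^{\operatorname{rk}U_i}$. The index $0$ contributes $\operatorname{rk}U_0$ copies of Example 3.3.2(2). This proves the claim.

Combining it with (6.1), we find
$$\Theta_{\rho\oplus\zeta_{\mathcal L}}(o_{\mathcal L})=\gamma^{-\operatorname{rk}U_0-\operatorname{rk}N_0}(\epsilon q)^{\operatorname{rk}U_0}\,\Sigma(\mathcal L_\bullet)=\gamma^{-\chi(\mathcal V_0)}\,\Sigma(\mathcal L_\bullet).\qquad∎$$

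**Corollary 6.2.2.** *For any $R$ and any two polarizations,*
$$\gamma^{-\chi(\mathcal V_0)}\Sigma(\mathcal L_\bullet)=(o_{\mathcal L}/o_{\mathcal L'})\,\gamma^{-\chi(\mathcal V_0')}\Sigma(\mathcal L'_\bullet).$$

*Proof.* Assume that $S$ is affine, and choose $\rho$. The resolution $\rho\oplus\zeta_{\mathcal L}\oplus\zeta_{\mathcal L'}\oplus\bar\zeta_{\mathcal L'}$ is a stabilization of both $\rho\oplus\zeta_{\mathcal L}$ and $\rho\oplus\zeta_{\mathcal L'}$. Its orthogonal bundle has a Lagrangian, namely the sum of $\Lambda$ and a diagonal. Apply Lemma 5.3.1 twice, and then Theorem 6.2.1. ∎

### 6.3. Transverse Lagrangians

We now compute $o_{\mathcal L}/o_{\mathcal L'}$. For a nondegenerate quadratic space $T$ over a finite extension $k'$ of $k$, put
$$G(T)=\sum_{t\in T}\psi(\mathrm{Tr}_{k'/k}Q(t)),\qquad w(T)=|T|^{-1/2}G(T).$$
The invariant $w$ is multiplicative and is unchanged by isotropic reduction. In even dimension it is $1$ if $T$ is split, and $-1$ otherwise.

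Over a field, let $\mathcal L,\mathcal L'$ be generically transverse Lagrangians in a resolved symplectic bundle $\mathcal M$. Put
$$\mathcal T=\mathcal M/(\mathcal L+\mathcal L'),\qquad T=H^0(\mathcal T),\qquad W=\overline{H(\mathcal J)}\oplus H(\mathcal J').$$

**Lemma 6.3.1.** *The bundle $U=H(\mathcal I)$ embeds diagonally in $W$ as an isotropic subspace, and $U^\perp/U\cong T$. Represent $t\in T$ near the support of $\mathcal T$ as $v-v'$, with $v,v'$ rational sections of $\mathcal J,\mathcal J'$ whose difference is regular. Then $t$ corresponds to the polar parts of $(v,v')$ along the support, and $Q(t)=\frac12(v',v)$ is a sum of residues there.*

*Proof.* The sequence $0\to\mathcal I\to\mathcal J\oplus\mathcal J'\to\mathcal J+\mathcal J'\to0$ and acyclicity show that $U$ injects into $W$, with quotient $H^0(\mathcal A/(\mathcal J+\mathcal J'))$. The subspace $U^\perp/U$ is the kernel of the map to $H^0(\mathcal A/\mathcal I^\perp)=U^*$, and this kernel is $T$.

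For the last assertion, take $X_+$ to be a small neighbourhood of the support and $X_-$ to be the complement of the support. Then $v_-=v'_-$, so
$$Q(v')-Q(v)=\tfrac12(v'-v,v_-)=\tfrac12(v',v).\qquad∎$$

Now let $S$ be a geometric point, and let $\mathcal L_\bullet,\mathcal L'_\bullet$ be generically transverse polarizations. Assume that all the projections from the $\mathcal M_i^\flat$ are isomorphisms near the supports of all the $\mathcal T_j$. We obtain isometries $T_0\cong\cdots\cong T_l=F^*T_0$. By Lang's theorem they define a quadratic space $T_k$ over $k$, of dimension $\chi(\mathcal V_0)+\chi(\mathcal V_0')$.

**Proposition 6.3.2.** *In this situation,*
$$o_{\mathcal L}/o_{\mathcal L'}=(-1)^{d/2}\,\gamma^{\chi(\mathcal V_0')-\chi(\mathcal V_0)}\,q^{-\chi(\mathcal V_0')}\,G(T_k).$$

*Proof.* Write $D,D'$ for the Lagrangians of §5.2 attached to $\zeta_{\mathcal L},\zeta_{\mathcal L'}$. In $E_{\rho\oplus\zeta_{\mathcal L}\oplus\zeta_{\mathcal L'}}$ we must compare $\Lambda\oplus D'$ with $\Lambda'\oplus D$. Let $j$ be the dimension of their intersection. Since $\operatorname{rk}\Lambda=d/2+\operatorname{rk}U+\operatorname{rk}N$, formula (6.1) gives
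$$o_{\mathcal L}/o_{\mathcal L'}=(-1)^{d/2+\operatorname{rk}U+j}.$$

Let $C_i\subset W_{i-1}\oplus\overline{W_i}$ be the image of $\Lambda_i\times_{E_i}\Lambda_i'$. It is isotropic. The map $\Lambda_i\oplus\Lambda_i'\to E_i$ is surjective, because $\mathcal J_i^\flat\oplus\mathcal J_i'^\flat\to\mathcal A_i^\flat$ has torsion cokernel. Taking orthogonal complements shows that $\Lambda_i\times_{E_i}\Lambda_i'\to C_i$ is injective.

The space $C_i$ contains $U_{i-1}\oplus U_i$. Given $t\in T_{i-1}=T_i$, apply the construction of Lemma 6.3.1 with rational sections of $\mathcal J_i^\flat$ and $\mathcal J_i'^\flat$ whose difference is regular in $\mathcal A_i^\flat$. This gives an element of $C_i$ lying over $(t,t)$. So $C_i$ contains the Lagrangian
$$\{(w,w')\in U_{i-1}^\perp\oplus U_i^\perp:\ w\text{ and }w'\text{ have the same image in }T_i\},$$
and therefore equals it.

Consequently $j$ is the dimension of the intersection of $\bigoplus C_i$ with $D\oplus D'$. The latter consists of diagonals and the graph of an isometry $\Phi:W_0\to F^*W_0$. This isometry comes from a $k$-structure on $W_0$ whose Gauss sum is $(-\gamma)^{\operatorname{rk}N_0}(-\epsilon\gamma)^{\operatorname{rk}N_0'}$.

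Choose another $k$-structure on $W_0$, for which $U_0$ is rational and $U_0^\perp/U_0$ is $T_k$. Its Gauss sum is $q^{\operatorname{rk}U_0}G(T_k)$. Let $\Phi_1$ be its isometry. If we replace $\Phi$ by $\Phi_1$, the intersection has dimension $\operatorname{rk}U+\dim T_k$. The replacement multiplies $(-1)^j$ by $\det(\Phi_1^{-1}\Phi)$. This determinant is the quadratic character of the ratio of the two discriminants, which is the ratio of the two Gauss sums. Hence
$$o_{\mathcal L}/o_{\mathcal L'}=(-1)^{d/2+\dim T_k}\,\frac{q^{\operatorname{rk}U_0}\,G(T_k)}{(-\gamma)^{\operatorname{rk}N_0}(-\epsilon\gamma)^{\operatorname{rk}N_0'}} .$$
To conclude, use $\epsilon\gamma=q/\gamma$ and $\operatorname{rk}N_0+\operatorname{rk}N_0'=2\operatorname{rk}U_0+\dim T_k$. ∎

## 7. Modularity of higher theta series

In this section we specialize to unitary groups and prove the results of §1.2.

### 7.1. Proof of Theorem 1.2.1

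The bundle $\mathcal Hom(\mathcal G_j,\mathcal F_i)$ has a perfect skew-Hermitian form valued in $\nu^*\omega$. Its trace makes $\nu_*\mathcal Hom(\mathcal G_j,\mathcal F_i)$ a symplectic bundle. Let $\mathcal M_\bullet$ be the chain of these bundles for
$$(j,i)=(0,0),(0,1),\dots,(0,r),(1,r),\dots,(s,r).$$
Put $\mathcal F_i^\flat=\mathcal F_{i-1}\cap\mathcal F_i$ and $\mathcal G_j^\sharp=\mathcal G_{j-1}+\mathcal G_j$. For the $\mathcal M^\flat$, take the bundles
$$\nu_*\mathcal Hom(\mathcal G_0,\mathcal F_i^\flat)\qquad\text{and}\qquad\nu_*\mathcal Hom(\mathcal G_j^\sharp,\mathcal F_r).$$
If $r=s=0$, take $l=1$ and use the graph of the given isomorphism.

Near each point of $X'_S$, one of the two projections is an isomorphism, since a leg is disjoint from its conjugate. So these are Lagrangian sub-bundles, and $\mathcal M_\bullet$ is a symplectic shtuka of degree $rn'+sn$. Define
$$\widetilde{\mathcal S}=\mathrm{or}(\mathcal M_\bullet),\qquad Z^{s,r}=\Theta(\mathcal M_\bullet,o),$$
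where $o$ is the tautological orientation over $\widetilde{\mathcal S}$. The class is anti-invariant by Theorem 5.3.2.

Now let $n'=2m$ and work over $\mathrm{Sht}^s_{P_m}\times\mathrm{Sht}^r_{U(n)}$. The sub-bundles $\nu_*\mathcal Hom(\mathcal G_j/\mathcal E_j,\mathcal F_i)$ are Lagrangian, with quotients $\nu_*\mathcal Hom(\mathcal E_j,\mathcal F_i)$.

Gluing $\mathcal E_{j-1}$ near $y_j$ to $\mathcal E_j$ near $\sigma y_j$ gives a sub-bundle $\mathcal E_j^\sharp\subset\mathcal G_j^\sharp$. The images $\mathcal V^\flat$ are then $\nu_*\mathcal Hom(\mathcal E_0,\mathcal F_i^\flat)$ and $\nu_*\mathcal Hom(\mathcal E_j^\sharp,\mathcal F_r)$. They are sub-bundles for the same reason as before, so we have a polarization $\mathcal L_\bullet$.

Its special cycle is, by definition, the derived stack $\mathcal Z$ of §1.2. For $s=0$ it is the derived special cycle of [FYZ2, §§5–6], whose fundamental class is $\sum_a[\mathcal Z^r_{\mathcal E}(a)]$; see also [FK, §10.7.1].

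The boundary map $\partial$ is, up to sign, composition with $e_{\mathcal G_0,\mathcal E_0}$. So $\mathfrak q$ is a fixed nonzero multiple of $\langle e_{\mathcal G_0,\mathcal E_0},a(t)\rangle$. We scale the symplectic form once and for all so that they are equal. By Riemann–Roch,
$$\chi(\mathcal V_0)=n(m\deg\mathfrak L-\deg\mathcal E_0).\tag{7.1}$$
The orientation $o_{\mathcal L}$ is the required lift to $\widetilde{\mathcal S}$. Theorem 6.2.1 identifies the pullback of $Z^{s,r}$ with $\widetilde Z^{s,r}_m$. ∎

**Remark 7.1.1.** Theorem 5.3.2 also applies when $\mathcal G_\bullet$ and $\mathcal F_\bullet$ are modified simultaneously at $r$ common legs, with $\mathcal M_i^\flat=\mathcal M_{i-1}\cap\mathcal M_i$. The degree is then $r(n+n'-2)$. When this is even, we obtain a class on a double cover of $\mathrm{Sht}^r_{U^-(n')}\times_{(X')^r}\mathrm{Sht}^r_{U(n)}$, whose codimension is half the relative dimension over $(X')^r$.

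### 7.2. Hermitian Gauss sums

**Lemma 7.2.1.** *Let $T$ be a finite-length $\mathcal O_{X'}$-module with divisor $\nu^*D$. Suppose $T$ has a nondegenerate quadratic form over $k$ such that $B(fx,y)=B(x,\sigma(f)y)$. Then $w(T)=\eta(D)$.*

*Proof.* Both sides are unchanged under reduction by an isotropic submodule, so assume there is none. Then $T$ is supported at inert places, because at a split place the part over one of the two points is isotropic. Each local part is killed by the maximal ideal $\mathfrak m$, because otherwise the last nonzero $\mathfrak m^jT$ is isotropic.

So $T$ is a sum of Hermitian lines over residue fields. A line at an inert place $v$ has Gauss sum $1+(q_v+1)(-1)=-q_v$, and so contributes $-1=\eta(v)$. ∎

Let $\mathcal E,\mathcal E'\subset\mathcal G$ be generically transverse Lagrangians. The divisor of $\det(\mathcal E\to\mathcal G/\mathcal E')$ is $\sigma$-invariant by duality, so it has the form $\nu^*D$. We have
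$$\nu^*\mathcal O(D)=(\sigma^*\det\mathcal E')^{-1}\otimes\nu^*\mathfrak L^m\otimes(\det\mathcal E)^{-1}.$$
Since $\eta$ is trivial on norms, $\mu\circ\sigma^*=\mu^{-1}$. Therefore
$$\eta(D)^n=\eta(\mathfrak L)^{mn}\,\mu(\det\mathcal E')/\mu(\det\mathcal E).\tag{7.2}$$
For the corresponding Lagrangians in $\nu_*\mathcal Hom(\mathcal G,\mathcal F)$, the module $T$ has divisor $n\,\nu^*D$. By the residue formula of Lemma 6.3.1, its form is of the kind considered in Lemma 7.2.1.

Any two Lagrangians of $\mathcal G$ are generically transverse to a third. Indeed, the Lagrangian Grassmannian of the generic fibre is a rational variety over the infinite field $k(X)$.

### 7.3. Proof of Theorem 1.2.3

First let $\mathcal E,\mathcal E'$ be generically transverse. The leg map of $\mathrm{Sht}^r_{U(n)}$ is smooth [FYZ1, Lemma 6.9]. So each connected component contains a geometric point whose legs avoid $\nu^*D$. We compute the locally constant function $o_{\mathcal L}/o_{\mathcal L'}$ at such a point.

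Here $d/2=rm$. Corollary 6.2.2, Proposition 6.3.2 and Lemma 7.2.1 give, with coefficients in $R$,
$$q^{-\chi(\mathcal V_0)/2}\,\Sigma(\mathcal L_\bullet)=(-1)^{rm}\,\eta(D)^n\,q^{-\chi(\mathcal V_0')/2}\,\Sigma(\mathcal L'_\bullet).$$
By (7.1) and (7.2), the classes in Theorem 1.2.3 for $\mathcal E$ and $\mathcal E'$ differ by the factor $(-1)^{rm}\eta(\mathfrak L)^{mn}$. This sign does not depend on the pair.

For arbitrary $\mathcal E$ and $\mathcal E'$, pass through a third Lagrangian transverse to both. The sign then occurs twice, so the two classes are equal. ∎

### 7.4. Proof of Proposition 1.2.2

We work over $k'$, and compose $\mu$ and $\eta$ with the norm from $k'$ to $k$. The generic fibre of $\mathcal G_0$ is split at every place, so it is split by the Hasse principle.

Choose a Lagrangian $\mathcal E_0\subset\mathcal G_0$ and transport it to Lagrangians $\mathcal E_j\subset\mathcal G_j$. This gives a polarization of $\mathcal M_\bullet$, except that $\mathcal E_s$ need not equal ${}^\tau\mathcal E_0$. By Lemma 4.2.2 there is a resolution $\rho$ over $k'$. Frobenius acts on $\mathrm{or}(E_\rho)$ by $w(E_\rho)$.

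The Lagrangians $\Lambda_i$ still exist, and they show that $w(E_i)=w(N_{i-1})/w(N_i)$. Hence
$$w(E_\rho)=w(N_0)/w(N_l)=w(F^*N_0)/w(N_l).$$
The spaces $F^*N_0$ and $N_l$ are attached to the Lagrangians ${}^\tau\mathcal E_0$ and $\mathcal E_s$ of the same bundle. Compare each with a third Lagrangian transverse to both. Lemmas 6.3.1 and 7.2.1, together with (7.2), give
$$w(E_\rho)=\mu(\det{}^\tau\mathcal E_0)/\mu(\det\mathcal E_s)=\mu(\det\mathcal E_0)/\mu(\det\mathcal E_s).$$
At the $j$-th step, $\det\mathcal E_j$ is either $(\det\mathcal E_{j-1})(-y_j)$ or $(\det\mathcal E_{j-1})(\sigma y_j)$. In both cases its value under $\mu$ is divided by $\mu(y_j)$. So $w(E_\rho)=\prod_j\mu(y_j)$, as claimed.

If $s=0$ the product is empty, and if $n$ is even we may take $\mu=1$. In these cases the cover splits at every finite-field point of the smooth stack $\mathcal S$. By Chebotarev's theorem it is trivial. ∎
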